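# On the sharp mass threshold for scattering and asymptotic stability in the discrete Schrödinger equation with a large power

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the discrete Schrödinger equation with nonlinearity $|u|^{2\sigma}u$ and $\sigma$ large. In $\mathbb Z^d$ we prove that every solution whose mass is below the least mass $M_*$ of a nonzero standing wave scatters. This is a corrected form of a conjecture by Weinstein. In $\mathbb Z$, for the potentials considered by Cuccagna & Tarulli, we extend their asymptotic decomposition from a neighborhood of a small standing wave to the largest ball of $\ell^2$ in which it can hold. Without potential, we also classify the solutions of mass $M_*$, and we show that a solution of arbitrary mass either scatters or concentrates at least the mass $M_*$. The proofs rest on a lattice substitute for the virial identity.

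## §1 Introduction

Let $\Delta$ be the nearest neighbor Laplacian in $\mathbb Z^d$,
$$(\Delta u)(n)=\sum_{|m-n|=1}\big(u(m)-u(n)\big).$$
For a bounded real potential $q$ set $H=-\Delta+q$. Our subject is the equation
$$i\partial_tu-Hu+f(u)=0,\qquad f(u)=|u|^{2\sigma}u, \tag{1.1}$$
where $\sigma$ is a large real number. It is globally well posed in $\ell^2$ and conserves the mass and the energy,
$$M(u)=\|u\|_{\ell^2}^2,\qquad E(u)=\langle Hu,u\rangle-\frac1{\sigma+1}\sum_n|u(n)|^{2\sigma+2}.$$
We call $\psi\in\ell^2$ a *standing wave* if $e^{i\omega t}\psi$ solves (1.1) for some real $\omega$. We write $\ell^{p,s}$ for the space with norm $\|(1+|n|^2)^{s/2}u\|_{\ell^p}$.

We treat two cases.

**(A)** $d\ge1$ and $q=0$.

**(B)** $d=1$ and $H$ satisfies the hypotheses of Cuccagna & Tarulli [CT]:

- (H1) $q\in\ell^{1,1}$.
- (H2) The equations $Hy=0$ and $Hy=4y$ have no nonzero bounded solution.
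- (H3) $H$ has exactly one eigenvalue $-E_0\notin[0,4]$.

In case (B), $\varphi_0$ is a real normalized eigenfunction. For large $\sigma$ the standing waves bifurcating from it can be continued beyond mass one, see Appendix A.

**Lemma 1.1.** *Assume (B). If $\delta>0$ is small and $\sigma$ is large in terms of $\delta$, there is a $C^1$ family of standing waves $\phi[z]$, for $z\in\mathbb C$ and $|z|^2\le1+\delta$, with*
$$\phi[e^{i\gamma}z]=e^{i\gamma}\phi[z],\qquad \langle\phi[z],\varphi_0\rangle=z,\qquad \|\phi[z]\|_{\ell^\infty}<1-\delta .$$

Let $\mathcal B$ be the set of these standing waves in case (B), and let $\mathcal B=\{0\}$ in case (A). We say that a solution *resolves* if there are $\psi_+\in\mathcal B$, $u_+\in\ell^2$ and a real function $\Theta$ such that
$$\lim_{t\to+\infty}\|u(t)-e^{i\Theta(t)}\psi_+-e^{it\Delta}u_+\|_{\ell^2}=0. \tag{1.2}$$
In case (A) this means that $u$ scatters. A standing wave outside $\mathcal B$ does not resolve. Our main result says that such waves determine the exact threshold for (1.2).

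**Theorem 1.2.** *Assume (A) or (B). There are $\delta>0$ and $\sigma_0$, depending only on $H$, such that the following holds for all $\sigma\ge\sigma_0$. Let*
$$M_*=\inf\{M(\psi):\ \psi\text{ is a standing wave},\ \psi\notin\mathcal B\}.$$
*Then every solution of (1.1) with $M(u)<M_*$ resolves. Moreover*
$$M_*=1+\frac{\log(4ed\sigma)}{2\sigma}+o(\sigma^{-1})\quad\text{as }\sigma\to\infty. \tag{1.3}$$

The symmetry $u(t)\mapsto\overline{u(-t)}$ gives the same conclusion as $t\to-\infty$. The next three theorems, with the same $\delta$ and $\sigma_0$, concern masses at and above the threshold.

**Theorem 1.3.** *Assume (A) and $\sigma\ge\sigma_0$. There are a standing wave $Q$, of frequency $\omega_*$, and a solution $W$, both of mass $M_*$, with the following properties.*

*(a) $W$ scatters as $t\to-\infty$, and $\inf_\theta\|W(t)-e^{i\theta}Q\|_{\ell^2}=O(t^{-2})$ as $t\to+\infty$.*

*(b) A solution of mass $M_*$ either scatters in both time directions or coincides, up to a phase and translations in space and time, with $e^{i\omega_*t}Q$, $W(t)$ or $\overline{W(-t)}$.*

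**Theorem 1.4.** *Let $\sigma\ge\sigma_0$.*

*(a) Assume (A) or (B), and $M(u)\le1+\delta$. Either $u$ resolves, or there is a fixed site $n$ with $|u(t,n)|^2\ge9/10$ for all large $t$.*

*(b) Let $d=1$ and $q=0$. There is an absolute constant $K$ such that, if $M(u)\le3/2$ and $E(u)\le-K$, then (1.2) holds with $\psi_+$ a nonzero standing wave.*

**Theorem 1.5.** *Assume (A) and $\sigma\ge\sigma_0$. If a solution of any mass does not scatter as $t\to+\infty$, then*
$$\lim_{R\to\infty}\ \limsup_{t\to+\infty}\ \sup_{x\in\mathbb Z^d}\sum_{|n-x|\le R}|u(t,n)|^2\ge M_*. \tag{1.4}$$

The example of $Q$ shows that the constant in (1.4) is optimal.

In case (B), formula (1.2) was proved for $\sigma\ge3$ and data close to a small standing wave in [CT] and by Kevrekidis, Pelinovsky & Stefanov [KPS]. Both papers follow the program of Soffer & Weinstein [SW]. Later work lowers the power for localized data [MP], allows two eigenvalues [C, M1, M2], or treats breathers of weakly coupled chains [B]. All these results require small radiation. In Theorem 1.2 the radiation may carry the whole mass, and the size of the ball is optimal.

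In case (A), Weinstein [W] proved that for $\sigma\ge2/d$ energy minimizers exist only above a positive mass $\nu$. He conjectured that all solutions of mass below $\nu$ decay. Decay is known for sufficiently small data, see Stefanov & Kevrekidis [SK] and Mielke & Patz [MiP]. A proof of the conjecture as stated is claimed in [H]. However, the statement is false for every $\sigma>2/d$, by an elementary argument given in Appendix B. The number $\nu$ has to be replaced by $M_*$, the threshold studied formally and numerically in [FKM]; see also [LST]. Theorem 1.2 proves the corrected conjecture in every dimension for large $\sigma$. To our knowledge it is the first sharp scattering threshold for (1.1).

Below mass $1-C/\sigma$ the nonlinearity is weak and Theorem 1.2 is perturbative. This is no longer so near $M_*$. There the nonlinear frequency $|u|^{2\sigma}$ reaches the size $\sqrt\sigma$, far larger than the width of the spectrum. Solutions can stay close to a standing wave for arbitrarily long times before they disperse.

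In $\mathbb R^d$ the models for Theorem 1.2 are the results of Kenig & Merle [KM], Dodson [D] and, with a potential, Nakanishi [N]. Theorem 1.3 corresponds to Duyckaerts & Merle [DM], Lemma 4.1 to the one-pass theorem of Nakanishi & Schlag [NS], and Theorem 1.5 to mass concentration [MT, Ke]. The threshold results in $\mathbb R^d$ use the virial identity. That identity comes from dilations and is not available on the lattice.

Our substitute is Lemma 2.2. We use the mass and the gauge symmetry to eliminate the amplitude at one site. The standing wave of least mass concentrated at that site is a degenerate critical point of the reduced energy. We prove that the momentum conjugate to the degenerate direction is monotone in time. Functionals of this kind come from instability theory [GSS, CP, O], where they are used in a small neighborhood of the wave. Here the monotonicity holds with no condition on the energy, in a region of fixed size. Up to the threshold mass, these regions contain every state on which the nonlinearity is effective.

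The results have two limitations. We have not computed $\sigma_0$, and we make no claim for the power $\sigma=3$ of [CT]. We also do not classify all the solutions in the second alternative of Theorem 1.4(a). For $d=1$ and $q=0$, those not covered by part (b) satisfy $9/10\le|u(t,n)|^2\le1+O(\sigma^{-1}\log\sigma)$ for large $t$.

As for notation, $\|\cdot\|$ is the $\ell^2$ norm, $\langle u,v\rangle=\sum u\bar v$ and $(u,v)=\operatorname{Re}\langle u,v\rangle$. Gradients and orthogonal complements in §2 and §5 refer to $(\cdot,\cdot)$. We denote by $\mathbf 1_n$ the indicator of the site $n$, and by $P_c$ the projection on the continuous spectral subspace of $H$. In §2–§4 the constants $c,C$ do not depend on $n$ or $\sigma$.

By the Arzelà–Ascoli theorem, a sequence of solutions with bounded masses has a subsequence converging at each site, locally uniformly in time, to a solution. We call this a *local limit*. The mass does not increase in such a limit.

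## §2 Reduction at one site and set up

Fix a site $n$. Let $\Pi$ be the projection on $Z=\{\xi\in\ell^2:\xi(n)=0\}$, and set
$$r_n(u)=\|\Pi u\|,\qquad b=\sum_{|m-n|=1}\mathbf 1_m,\qquad \beta=\|b\|=\sqrt{2d},\qquad a=b/\beta,\qquad h=2d+q(n).$$
For a solution of mass $M$, equation (1.1) gives $\big|\frac d{dt}|u(t,n)|^2\big|\le2\beta\sqrt M\,r_n(u(t))$. Hence
$$\Big|\frac d{dt}r_n(u(t))\Big|\le\beta\sqrt M\quad\text{for a.e. }t. \tag{2.1}$$

As long as $u(t,n)\ne0$ we can write
$$u=e^{i\theta}U_M(\xi),\qquad U_M(\xi)=\sqrt\rho\,\mathbf 1_n+\xi,\qquad \rho=M-\|\xi\|^2,\qquad \xi\in Z.$$
Since $H\mathbf 1_n=h\mathbf 1_n-b$, equation (1.1) becomes
$$\dot\theta=\rho^\sigma-h+\rho^{-1/2}(\xi,b),\qquad \dot\rho=-2\sqrt\rho\,\operatorname{Im}\langle\xi,b\rangle, \tag{2.2}$$
$$i\dot\xi=F_M(\xi):=\big(\rho^\sigma-h+\rho^{-1/2}(\xi,b)+\Pi H\big)\xi-\sqrt\rho\,b-f(\xi). \tag{2.3}$$
Direct differentiation gives $2F_M=\nabla(E\circ U_M)$, so $DF_M(\xi)$ is symmetric. For $\sigma\ge2$ the map $F_M$ is $C^3$. If $\xi$ is real and $F_M(\xi)=0$, then $U_M(\xi)$ is a standing wave.

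We split $F_M(\xi)=\rho^\sigma\xi-b+R_M(\xi)$, where
$$R_M(\xi)=(1-\sqrt\rho)b+\rho^{-1/2}(\xi,b)\xi+\Pi(H-h)\xi-f(\xi). \tag{2.4}$$
Now rescale by setting
$$\xi=X/\sqrt\sigma,\qquad M^\sigma=\Lambda\sqrt\sigma,\qquad \mathcal F_\sigma(X,\Lambda)=F_M(\xi).$$
Let $X$ be bounded and let $\Lambda$ vary in a compact subset of $(0,\infty)$. As $\sigma\to\infty$, $M$ tends to $1$ and its derivatives in $\Lambda$ tend to $0$. Therefore
$$\mathcal F_\sigma=\Lambda\Big(1-\frac{\|X\|^2}{\sigma M}\Big)^\sigma X-b+R_M\Big(\frac X{\sqrt\sigma}\Big)\ \longrightarrow\ \mathcal F_\infty:=\Lambda e^{-\|X\|^2}X-b \tag{2.5}$$
in $C^2$ on such sets, uniformly in $n$.

Set $X_\infty=a/\sqrt2$ and $\Lambda_\infty=\beta\sqrt{2e}=2\sqrt{ed}$. Let $P$ be the projection of $Z$ on $a^\perp$. At $(X_\infty,\Lambda_\infty)$ we have
$$\mathcal F_\infty=0,\qquad D_X\mathcal F_\infty=\sqrt2\,\beta P,\qquad \partial_\Lambda\mathcal F_\infty=a/\sqrt{2e}. \tag{2.6}$$
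We will also use the function
$$\mathcal V_\infty(X,\Lambda)=-(\mathcal F_\infty,a)=\beta-\Lambda e^{-\|X\|^2}(X,a).$$
At $(X_\infty,\Lambda_\infty)$ its Hessian in $X$ equals $4\beta$ on $\mathbb Ra$ and $2\beta$ on $a^\perp$.

**Lemma 2.1 (The turning point).** *For $\sigma$ large and each $n$, there are $M_n>0$ and real $\xi_n,p_n\in Z$ such that*
$$F_{M_n}(\xi_n)=0,\qquad DF_{M_n}(\xi_n)p_n=0,\qquad (p_n,a)=1.$$
*As $\sigma\to\infty$, uniformly in $n$,*
$$X_n:=\sqrt\sigma\,\xi_n\to X_\infty,\qquad \Lambda_n:=M_n^\sigma/\sqrt\sigma\to\Lambda_\infty,\qquad p_n\to a.$$

*Proof.* On real sequences consider
$$\Phi_\sigma(X,\Lambda,p)=\big(\mathcal F_\sigma,\ D_X\mathcal F_\sigma\,p,\ (p,a)-1\big).$$
By (2.6), $\Phi_\infty$ vanishes at $(X_\infty,\Lambda_\infty,a)$. Its derivative at this point sends $(X',\Lambda',p')$ to
$$\Big(\sqrt2\,\beta PX'+\frac{\Lambda'a}{\sqrt{2e}},\quad D_X^2\mathcal F_\infty(X',a)+\sqrt2\,\beta Pp',\quad (p',a)\Big).$$
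The first entry determines $\Lambda'$ and $PX'$. The component along $a$ of the second entry is $-4\beta(X',a)$, which determines the rest of $X'$. The remaining components determine $p'$. So the derivative is an isomorphism.

By (2.5), $\Phi_\sigma\to\Phi_\infty$ in $C^1$ near this point. The contraction principle gives a locally unique zero of $\Phi_\sigma$, and this zero converges to $(X_\infty,\Lambda_\infty,a)$. ∎

We set $Q_n=U_{M_n}(\xi_n)$. This is a standing wave of mass $M_n$, and $Q_n(n)\to1$ as $\sigma\to\infty$. In case (A) the $Q_n$ are translates of one another.

By (2.3) we have the identity
$$\frac d{dt}G=V_M(\xi),\qquad\text{where}\quad G=\operatorname{Im}\langle\xi,p_n\rangle,\quad V_M(\xi)=-(F_M(\xi),p_n). \tag{2.7}$$

**Lemma 2.2 (Monotonicity).** *There are $\delta_1\in(0,1/10)$ and $c>0$ such that, for $\sigma$ large, $1-\delta_1\le M\le M_n$ and $\|\xi\|\le\delta_1$,*
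$$V_M(\xi)\ge c\min\big\{1,\ \sigma(M_n-M)+\sigma\|\xi-\xi_n\|^2\big\}.$$

*Proof.* We have $0<\Lambda\le\Lambda_n$. For large $\sigma$, (2.4) gives $\|R_M(\xi)\|\le C\delta_1$. Fix $\delta_1$ so that $C\delta_1\le\beta/8$. Since $M\le2$,
$$\rho^\sigma\|\xi\|\le\Lambda\|X\|e^{-\|X\|^2/2}.$$
There are $R>1$ and $\Lambda_0>0$ such that the right hand side is at most $\beta/8$ whenever $\|X\|\ge R$ or $\Lambda\le\Lambda_0$. We also have $(b,p_n)=\beta$ and $\|p_n\|\le2$. So $V_M\ge\beta/2$ in both cases.

It remains to consider $\|X\|\le R$ and $\Lambda_0\le\Lambda\le\Lambda_n$. Write $\mathcal V_\sigma(X,\Lambda)=V_M(\xi)$. By (2.5) and Lemma 2.1, $\mathcal V_\sigma\to\mathcal V_\infty$ in $C^2$. Choose a product $\mathcal U$ of a ball and an interval, centered at $(X_\infty,\Lambda_\infty)$, such that for all large $\sigma$
$$D_X^2\mathcal V_\sigma\ge\beta,\qquad \partial_\Lambda\mathcal V_\sigma\le-c\qquad\text{in }\mathcal U. \tag{2.8}$$

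We have $e^{-\|X\|^2}(X,a)\le(2e)^{-1/2}$, with equality only at $X_\infty$. This expression depends only on the two numbers $(X,a)$ and $\|PX\|$. Hence $\mathcal V_\infty$ has a positive lower bound on $\{\Lambda\le\Lambda_\infty\}\setminus\mathcal U$. Since $\Lambda_n\to\Lambda_\infty$, it follows that $\mathcal V_\sigma\ge c$ outside $\mathcal U$, in the range under consideration.

At $(X_n,\Lambda_n)$ we have $\mathcal V_\sigma=0$. The symmetry of $DF_M$ also gives
$$D_X\mathcal V_\sigma\,X'=-(X',D_X\mathcal F_\sigma\,p_n)=0\qquad\text{for all }X'\in Z.$$
So in $\mathcal U$, by (2.8),
$$\mathcal V_\sigma(X,\Lambda)\ge c(\Lambda_n-\Lambda)+\tfrac\beta2\|X-X_n\|^2.$$
Finally, $\Lambda_n-\Lambda\ge\sigma\Lambda(M_n-M)/M$ by convexity of $M\mapsto M^\sigma$. ∎

## §3 Spacetime estimates and the truncated equation

On a time interval, let $\|\eta\|_S$ be the sum of the norms of $\eta$ in $L^\infty_t\ell^2$, in $L^6_t\ell^\infty$ and, in case (B), in $L^2_t\ell^{2,-2}$.

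**Lemma 3.1.** *We have $\|e^{-itH}P_c\|_{\ell^1\to\ell^\infty}\le C(1+|t|)^{-1/3}$. If $\eta=P_c\eta$ solves $i\dot\eta=H\eta+P_c(g_1+g_2)$, where $g_2=0$ in case (A), then on any interval containing $0$*
$$\|\eta\|_S\le C\big(\|\eta(0)\|+\|g_1\|_{L^1_t\ell^2}+\|g_2\|_{L^2_t\ell^{2,2}}\big). \tag{3.1}$$

For case (B) see Theorem 1.3 and Lemmas 3.1 and 3.3–3.5 in [CT]. Case (A) follows from the dispersive estimate of [SK] by the $TT^*$ argument.

Given a small $\delta>0$, choose a smooth $\chi$ equal to $1$ on $[0,1-\delta]$ and to $0$ on $[1-\delta/2,\infty)$. Set $\tilde f(u)=\chi(|u|)f(u)$. Then
$$|D^k\tilde f(u)|\le\varepsilon|u|^{7-k}\quad(k=0,1,2),\qquad \varepsilon=C_\delta\sigma^2(1-\delta/2)^{2\sigma-6}. \tag{3.2}$$
For fixed $\delta$ we have $\varepsilon\to0$ as $\sigma\to\infty$. The *truncated equation* is (1.1) with $\tilde f$ in place of $f$. It conserves the mass, and it agrees with (1.1) as long as $\|u\|_{\ell^\infty}\le1-\delta$.

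In case (B), Appendix A constructs standing waves $\phi[z]=z(\varphi_0+g(|z|))$ of the truncated equation for $|z|\le2$. They have frequency $\omega(|z|)$ and satisfy
$$g=P_cg,\qquad \|g(s)\|_{\ell^{2,2}}+\|g'(s)\|_{\ell^{2,2}}\le C\varepsilon. \tag{3.3}$$
For $|z|^2\le1+\delta$ they are the waves of Lemma 1.1. In case (A) we put $\varphi_0=0$ and $\phi[z]=0$.

The next lemma is the argument of [CT], in the coordinates of [GNT], with $\varepsilon$ as the small parameter.

**Lemma 3.2.** *Let $\delta$ be small and let $\sigma$ be large in terms of $\delta$. Then every solution $u$ of the truncated equation with $M(u)\le1+\delta$ resolves. With $z(t)=\langle u(t),\varphi_0\rangle$, we have on $[0,\infty)$*
$$\|u-\phi[z]\|_S\le C,\qquad \|u(t)-z(t)\varphi_0-e^{-itH}P_cu(0)\|\le C\varepsilon. \tag{3.4}$$

*Proof.* Put $\eta=u-\phi[z]$, so that $\eta=P_c\eta$. In case (B), define $w$ by $\dot z=i\omega(|z|)z+w$. Then
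$$i\dot\eta+iD\phi[z]w=H\eta-\big(\tilde f(\phi+\eta)-\tilde f(\phi)\big).$$
By (3.2), the last bracket is bounded pointwise by $C\varepsilon(|\phi|^6|\eta|+|\eta|^7)$. Pairing with $\varphi_0$ gives $|w|\le C\varepsilon\|\eta\|_{\ell^{2,-2}}$.

Applying $P_c$ and using (3.3), we obtain the equation in Lemma 3.1 with
$$\|g_1\|\le C\varepsilon\|\eta\|_{\ell^\infty}^6,\qquad \|g_2\|_{\ell^{2,2}}\le C\varepsilon\|\eta\|_{\ell^{2,-2}}.$$
In case (A) the same holds with $g_2=0$. Thus on bounded intervals
$$\|\eta\|_S\le C+C\varepsilon(\|\eta\|_S+\|\eta\|_S^6).$$
For small $\varepsilon$, a continuity argument gives $\|\eta\|_S\le C$ on $[0,\infty)$.

Now apply (3.1) to the Duhamel integral. This gives the second bound in (3.4), and it shows that $e^{itH}\eta(t)$ converges in $\ell^2$ to some $\eta_+=P_c\eta_+$. In case (A) the proof is complete.

In case (B), $q$ is of trace class, so the wave operators exist and are complete [RS, §XI.3]. Hence $\|\eta(t)-e^{it\Delta}u_+\|\to0$ for some $u_+$. In particular $\eta(t)\rightharpoonup0$, and therefore
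$$M(u)=\|\phi[z(t)]\|^2+\|u_+\|^2+o(1).$$
By (3.3), the function $s\mapsto\|\phi[s]\|^2=s^2(1+\|g(s)\|^2)$ is strictly increasing. So $|z(t)|$ converges. Its limit is at most $\sqrt{1+\delta}$, and (1.2) follows. ∎

**Lemma 3.3 (No refocusing).** *Let $\tau>0$. Let $\delta$ be small in terms of $\tau$, and let $\sigma$ be large in terms of $\tau$ and $\delta$. If $u$ solves the truncated equation, $M(u)\le1+\delta$ and $\|u(0)\|_{\ell^\infty}\ge1-\delta$, then*
$$\|u(t)\|_{\ell^\infty}<1-\delta\qquad\text{for all }t\ge\tau.$$

*Proof.* There are $n$ and $|\gamma|=1$ with $\|u(0)-\gamma\mathbf 1_n\|\le2\sqrt\delta$. Let $\kappa=\|\varphi_0\|_{\ell^\infty}$. We have $\kappa<1$, because an eigenfunction cannot be supported at one site. By (3.4) and Lemma 3.1,
$$\|u(t)\|_{\ell^\infty}\le\kappa\sqrt{1+\delta}+C(1+t)^{-1/3}+2\sqrt\delta+C\varepsilon.$$
This proves the claim for $t\ge T$, where $T$ depends only on $H$.

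For $\tau\le t\le T$ we have $\|u(t)-e^{-itH}u(0)\|\le CT\varepsilon$. So it suffices to show that
$$\sup_{\tau\le t\le T}\ \sup_n\|e^{-itH}\mathbf 1_n\|_{\ell^\infty}<1. \tag{3.5}$$
In case (A) the kernel is a product of one dimensional kernels, so we may assume $d=1$.

The translates of $q$, together with $0$, form a compact set for pointwise convergence. On this set, $e^{-itH}\mathbf 1_0\in\ell^2$ depends continuously on $t$ and on the potential. If (3.5) failed, we would therefore have
$$e^{-itH'}\mathbf 1_0=\gamma'\mathbf 1_m$$
for some $t\neq0$, some $m$, some $|\gamma'|=1$ and an operator $H'$ with summable potential.

For $\lambda\in(0,4)$, let $y$ solve $H'y=\lambda y$ with $y(0)=1$ and $y(1)=0$. This solution is bounded, and $y(m)$ is a polynomial in $\lambda$. The operator $H'$ is bounded on $\ell^1$ and on $\ell^\infty$, so we may pair the last identity with $y$. We obtain $e^{-it\lambda}=\gamma'y(m)$ for all $\lambda\in(0,4)$. This is impossible. ∎

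## §4 Proof of Theorems 1.2 and 1.4

We choose the parameters in the following order.

1. Take $\delta_1$ from Lemma 2.2 and set $\tau=\delta_1/(4\beta)$.
2. Take $\delta$ so small that Lemmas 1.1, 3.2 and 3.3 apply and $\sqrt{3\delta}\le\delta_1/2$.
3. Take $\sigma_0\ge37$ so large that all the previous lemmas apply for $\sigma\ge\sigma_0$ and, for every $n$,
$$M_n<1+\delta,\qquad Q_n(n)>1-\delta,\qquad \|\xi_n\|<\delta_1.$$

**Lemma 4.1 (One pass).** *Let $u$ solve (1.1) with $M(u)\le1+\delta$. Let $I$ be the smallest interval containing all $t$ with $\|u(t)\|_{\ell^\infty}\ge1-\delta$.*

*(a) If $I\ne\emptyset$, then $M(u)\ge(1-\delta)^2\ge1-\delta_1$, and there is a site $n$ with $r_n(u(t))\le\delta_1$ for all $t\in I$.*

*(b) If $I$ is empty or bounded above, then $u$ resolves.*

*Proof.* The bound on the mass is clear. Note also that
$$|u(t,n)|\ge1-\delta\quad\text{implies}\quad r_n(u(t))\le\sqrt{3\delta}\le\delta_1/2. \tag{4.1}$$
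Suppose that $|u(t_0,n)|\ge1-\delta$ and that $r_n$ reaches $\delta_1$ after $t_0$, for the first time at $t_2$. Let $t_1$ be the last time in $[t_0,t_2]$ with $|u(t_1,n)|\ge1-\delta$. By (2.1) and (4.1), $t_2-t_1\ge\tau$.

On $[t_1,t_2]$ we have $\|u\|_{\ell^\infty}\le1-\delta$. There $u$ coincides with the solution $\tilde u$ of the truncated equation with $\tilde u(t_1)=u(t_1)$. By Lemma 3.3, $\|\tilde u(t)\|_{\ell^\infty}<1-\delta$ for $t\ge t_1+\tau$. Hence $\tilde u$ solves (1.1) on all of $[t_1,\infty)$. It follows that $u=\tilde u$ there, and that $I$ does not meet $[t_2,\infty)$.

Consequently, between any two times at which $\|u\|_{\ell^\infty}\ge1-\delta$, we have $r_n<\delta_1$ for the site $n$ that is large at the earlier time. The same site is then the large one at the later time. This proves (a).

Under the hypothesis of (b), $u$ solves the truncated equation for large $t$, so Lemma 3.2 applies. ∎

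*Proof of Theorem 1.2.* Let $M_\sharp=\inf_nM_n$ and suppose $M=M(u)<M_\sharp$. On the interval $I$ of Lemma 4.1 we can use the coordinates of §2 at a single site. There $|G|\le2\delta_1$, while (2.7) and Lemma 2.2 give
$$\dot G\ge c\min\{1,\sigma(M_\sharp-M)\}.$$
Hence
$$|I|\le C+\frac C{\sigma(M_\sharp-M)}, \tag{4.2}$$
and $u$ resolves.

A standing wave that resolves belongs to $\mathcal B$. Indeed, the first two terms in (1.2) stay in a compact set while the third tends weakly to zero, so $u_+=0$. Thus $M_*\ge M_\sharp$.

On the other hand $Q_n\notin\mathcal B$, because $Q_n(n)>1-\delta$. Therefore $M_*=M_\sharp$. Formula (1.3) follows from $\Lambda_n\to2\sqrt{ed}$, which holds uniformly in $n$. ∎

In case (A), combine (4.2) with (3.4) on the two half lines outside $I$. For each $m<M_*$ we obtain
$$\sup_{M(u)\le m}\|u\|_{L^6(\mathbb R,\ell^\infty)}<\infty. \tag{4.3}$$

*Proof of Theorem 1.4.* If $u$ does not resolve, then $I$ is unbounded above. On $I$ we have $|u(t,n)|^2\ge(1-\delta)^2-\delta_1^2\ge9/10$. This proves (a).

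Under the hypotheses of (b), conservation of energy gives
$$\|u(t)\|_{\ell^\infty}^{2\sigma}\ge\tfrac23K\sigma>1\qquad\text{for all }t.$$
Since $M<2$, the maximum is always attained at the same site, say $n=0$. In the coordinates of §2 we have $\rho^\sigma\ge\frac23K\sigma$ and $\|\xi\|^2\le1/2$.

Let $H_D=-\Pi\Delta\Pi$, acting on $Z$. On each half line it acts as $-\Delta$ on odd sequences, so it satisfies the dispersive estimate of Lemma 3.1. For $|\zeta|<1$, its resolvent at $2-\zeta-\zeta^{-1}$ has kernel
$$\frac{\zeta^{|j-k|}-\zeta^{j+k}}{\zeta^{-1}-\zeta},\qquad j,k\ge1,$$
which is bounded by $\min(j,k)$. So the resolvent is uniformly bounded from $\ell^{2,2}$ to $\ell^{2,-2}$. These are the two facts from which [CT, §3] derives (3.1), including the weighted norms. Hence (3.1) holds for $H_D$.

For $\rho\le3/2$ with $\rho^\sigma\ge\frac23K\sigma$, the contraction principle in $\ell^{2,2}$ gives a real solution $\Xi(\rho)\in Z$ of
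$$\big(\rho^\sigma-2+\rho^{-1/2}(\Xi,b)+H_D\big)\Xi=\sqrt\rho\,b+f(\Xi).$$
It satisfies
$$\|\Xi\|_{\ell^{2,2}}\le C\rho^{-\sigma},\qquad \|\Xi'\|_{\ell^{2,2}}\le C\sigma\rho^{-\sigma}\le C/K.$$
By (2.3), $\sqrt\rho\,\mathbf 1_0+\Xi(\rho)$ is a standing wave. Its mass is a strictly increasing function of $\rho$.

Set $\eta=\xi-\Xi(\rho(t))$. From (2.2) and (2.3),
$$i\dot\eta=(\dot\theta+H_D)\eta+\rho^{-1/2}(\eta,b)\Xi-i\dot\rho\,\Xi'-\big(f(\xi)-f(\Xi)\big),\qquad \dot\rho=-2\sqrt\rho\operatorname{Im}\langle\eta,b\rangle.$$
Therefore $v=e^{i\theta}\eta$ solves $i\dot v=H_Dv+g_1+g_2$, with
$$\|g_1\|\le\varepsilon'\|v\|_{\ell^\infty}^6,\qquad \|g_2\|_{\ell^{2,2}}\le(C/K+\varepsilon')\|v\|_{\ell^{2,-2}}.$$
Here $\varepsilon'\to0$ as $\sigma\to\infty$, because $\|\xi\|_{\ell^\infty}$ and $\|\Xi\|_{\ell^\infty}$ are at most $3/4$.

Take $K$ large and enlarge $\sigma_0$ if necessary. The continuity argument of Lemma 3.2 then shows that $e^{itH_D}v(t)$ converges in $\ell^2$. Extended by zero to $\ell^2$, the operator $H_D$ is a finite rank perturbation of $-\Delta$, and it is absolutely continuous on $Z$. Hence $\|v(t)-e^{it\Delta}u_+\|\to0$ for some $u_+$. Conservation of mass now shows that $\rho(t)$ converges, which gives (1.2). ∎

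## §5 Proof of Theorem 1.3

Here we assume (A). We fix $\sigma$ and allow the constants to depend on it. Set
$$Q=Q_0,\qquad p=p_0,\qquad F=F_{M_*},\qquad V=V_{M_*}.$$

**Lemma 5.1.** *A solution of mass $M_*$ that does not scatter as $t\to+\infty$ satisfies, after a translation, $\xi(t)\to\xi_0$. If it scatters in neither time direction, it is the standing wave, up to a phase and a translation.*

*Proof.* By Lemma 4.1 we may assume that $\|\xi(t)\|\le\delta_1$ for large $t$. Since $G$ is bounded, (2.7) and Lemma 2.2 give
$$\int^\infty\min\{1,\|\xi-\xi_0\|^2\}\,dt<\infty.$$
As $\dot\xi$ is bounded, $\xi(t)\to\xi_0$. In particular $G(t)\to0$.

If the solution scatters in neither direction, then $I=\mathbb R$. The function $G$ is nondecreasing and tends to $0$ at both ends. So $G\equiv0$, and Lemma 2.2 gives $\xi\equiv\xi_0$. ∎

**Lemma 5.2.** *There is a solution $W$ of mass $M_*$ that scatters as $t\to-\infty$ but not as $t\to+\infty$.*

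*Proof.* Let $u_k$ be the solution with data $U_{M_*}(\xi_0-ip/k)$, so that $G(0)<0$. It cannot satisfy $\|\xi\|\le\delta_1$ for all $t\le0$. Otherwise the argument of Lemma 5.1 would give $G\to0$ as $t\to-\infty$, whereas $G(t)\le G(0)$ for $t\le 0$.

Let $t_k<0$ be the last negative time with $\|\xi(t_k)\|=\delta_1$. By continuous dependence on the data, $t_k\to-\infty$. Let $W$ be a local limit of $u_k(t_k+\cdot)$. Then
$$|W(t,0)|^2\ge M_*-\delta_1^2\quad\text{for }t\ge0,\quad\text{with equality at }t=0.$$
So $W$ does not scatter forward. Since $M(W)\le M_*$, Theorem 1.2 gives $M(W)=M_*$.

The equality at $t=0$, together with $\|\xi_0\|<\delta_1$, shows that $W$ is not one of the standing waves in Lemma 5.1. Hence $W$ scatters backward. ∎

The next lemma and time reversal complete the proof of Theorem 1.3.

**Lemma 5.3.** *Up to time translation, at most one nonconstant solution of $i\dot\xi=F(\xi)$ converges to $\xi_0$ as $t\to+\infty$. It satisfies $\|\xi(t)-\xi_0\|=O(t^{-2})$.*

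*Proof. Coordinates.* The operator $L=DF(\xi_0)$ acts on real and imaginary parts by symmetric operators $L_+$ and $L_-$. By (2.5) and (2.6), $\sigma^{-1/2}L$ is close in norm to $\sqrt2\,\beta P$, provided $\sigma_0$ is large enough. Hence $L_-$ is positive and invertible. Since $L_+p=0$, the operator $L_+$ is nonnegative, and $0$ is an isolated simple eigenvalue.

Let $\tilde p=L_-^{-1}p$, so that $(\tilde p,p)>0$. Decompose
$$\zeta:=\xi-\xi_0=xp+iy\tilde p+w,\qquad x,y\in\mathbb R,\qquad (\operatorname{Re}w,\tilde p)=(\operatorname{Im}w,p)=0.$$
The space of such $w$ is invariant under $-iL$. On it, $(Lw,w)^{1/2}$ is an equivalent norm, and the linear flow preserves this norm. Furthermore,
$$(L\zeta,\zeta)=(\tilde p,p)y^2+(Lw,w),\qquad G=(\tilde p,p)y.$$
We have $V(\xi_0)=0$ and $DV(\xi_0)=0$, and $D^2V(\xi_0)$ is positive by Lemma 2.2. So for some $k>0$
$$\begin{aligned}\dot x&=y+O(\|\zeta\|^2),\\ \dot y&=kx^2+O\big(\|\zeta\|(|y|+\|w\|)+\|\zeta\|^3\big),\\ \dot w&=-iLw+O(\|\zeta\|^2).\end{aligned} \tag{5.1}$$

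*The rate.* A solution converging to $\xi_0$ has the energy of $Q$, so $(L\zeta,\zeta)=O(\|\zeta\|^3)$. For large $t$ this gives
$$|y|+\|w\|\le C|x|^{3/2}. \tag{5.2}$$
In particular $x\ne0$ for a nonconstant solution. Then (5.1) becomes
$$\dot x=y+O(x^2),\qquad \dot y=kx^2+O(|x|^{5/2}).$$
It follows that $y<0$ and $\int_t^\infty x^2\,ds\le C|y(t)|$.

For a suitable $C_1>0$, the function $x-C_1y$ decreases to $0$. With (5.2), this shows that $x>0$ and that $x(s)\le2x(t)$ for $s\ge t$, once $t$ is large. Moreover
$$\frac d{dt}\Big(y^2-\frac23kx^3\Big)=O(x^4),\qquad \int_t^\infty x^4\,ds\le Cx(t)^{7/2}.$$
Hence $\dot x=-\sqrt{2k/3}\,x^{3/2}(1+o(1))$, and therefore
$$x=\frac{6+o(1)}{kt^2},\qquad |y|+\|w\|=O(t^{-3}). \tag{5.3}$$

*Uniqueness.* Take two nonconstant solutions converging to $\xi_0$, and let $T$ be large. By (5.3), we can shift one of them in time by $o(T)$ so that their $x$ coordinates agree at time $T$. In what follows, $o(1)$ refers to $T\to\infty$, uniformly for $t\ge T$.

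Denote differences by a hat. By (5.3), the quantity
$$\mathcal N=\sup_{t\ge T}\,t^2\big(|\hat x|+t|\hat y|+t^{1/2}\|\hat w\|\big)$$
is finite. Subtracting the equations and using $F\in C^3$, we get
$$\begin{aligned}\partial_t\hat x&=\hat y+O(t^{-2}\|\hat\zeta\|),\\ \partial_t\hat y&=(12+o(1))t^{-2}\hat x+O\big(t^{-2}(|\hat y|+\|\hat w\|)\big),\\ \partial_t\hat w&=-iL\hat w+O(t^{-2}\|\hat\zeta\|).\end{aligned}$$
Integrating the last equation from infinity gives $\|\hat w(t)\|\le C\mathcal Nt^{-3}$.

Set $h_+=t\hat y+3\hat x$ and $h_-=t\hat y-4\hat x$. The first two equations give
$$t\dot h_+=4h_++o(1)\mathcal Nt^{-2},\qquad t\dot h_-=-3h_-+o(1)\mathcal Nt^{-2}.$$
Integrating the equation for $h_+$ from infinity gives $|h_+|\le o(1)\mathcal Nt^{-2}$. Since $\hat x(T)=0$, we have $h_-(T)=h_+(T)$. Integrating the equation for $h_-$ from $T$ then gives $|h_-|\le o(1)\mathcal Nt^{-2}$.

Altogether $\mathcal N\le o(1)\mathcal N$. So $\mathcal N=0$ for large $T$. ∎

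## §6 Proof of Theorem 1.5

Let $m$ be the left hand side of (1.4), and suppose $m<M_*$. We show that $u$ scatters. Constants may depend on $u$ and $\sigma$, but not on the small number $\epsilon$ below.

A *cell* is a set $[j,j+1]\times\{n\}$ with $(j,n)\in\mathbb Z^{1+d}$. It is *large* for a solution $v$ if $|v|\ge\epsilon$ somewhere on it.

If $M(v)\le M(u)$, then $\|\dot v\|\le C\|v\|$ and $\|\dot v\|_{\ell^\infty}\le C\|v\|_{\ell^\infty}$. Hence
$$\sum_n\max_{[j,j+1]}|v(t,n)|^2\le C,\qquad \max_{[j,j+1]}\|v(t)\|_{\ell^\infty}^6\le C\int_j^{j+1}\|v\|_{\ell^\infty}^6dt. \tag{6.1}$$
By (6.1) and (4.3), the eighth powers of the maxima of $|v|$ over all cells have a bounded sum when $M(v)\le m$. So such a solution has at most $C_0\epsilon^{-8}$ large cells.

Split $f(u)=f_1+f_2$, where $f_1$ is the restriction of $f(u)$ to $\{|u|\ge\epsilon\}$. Then
$$\|f_2(t)\|\le C\epsilon^{2\sigma-6}\|u(t)\|_{\ell^\infty}^6. \tag{6.2}$$
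Suppose that $u$ has only finitely many large cells at positive times. Then $f_1=0$ for large $t$. For small $\epsilon$, (3.1), (6.2) and a continuity argument show that $u$ scatters. It remains to exclude infinitely many large cells.

Let $N=\lceil\epsilon^{-11}\rceil$ and take integers $T_k\to\infty$. Let $T_k'$ be the least integer such that $u$ has at least $N$ large cells with $T_k\le j\le T_k'$. By (6.1), their number is at most $N+C\epsilon^{-2}\le2N$.

After passing to a subsequence, we may assume that this number is constant. We may also assume that the relative position of any two of the cells is either constant or tends to infinity. This divides the cells into clusters.

Translating a cluster to the origin, we obtain a local limit of translates of $u$, which has mass at most $m$. So each cluster has at most $C_0\epsilon^{-8}$ cells, and the number $J$ of clusters satisfies
$$J\ge C_0^{-1}\epsilon^{-3}. \tag{6.3}$$

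On $[T_k,T_k'+1]$ we have $\|f_1\|_{L^1_t\ell^2}\le CN$. By (3.1) and (6.2), the norm $Y$ of $u$ in $L^6_t\ell^\infty$ on any initial subinterval satisfies
$$Y\le CN+C\epsilon^{2\sigma-6}Y^6.$$
Since $\sigma\ge37$, for small $\epsilon$ a continuity argument gives $Y\le CN$. Consequently
$$\|f_2\|_{L^1_t\ell^2}\le C\epsilon^{2\sigma-72}\le\epsilon/4. \tag{6.4}$$

In each cluster choose a point $(t,n)$ with $|u(t,n)|\ge\epsilon$ and with $t$ minimal. Apply Duhamel's formula at this point, starting from time $T_k$. On $[T_k,t)$ the function $f_1$ is supported in cells of other clusters.

The kernel of $e^{is\Delta}$ tends to zero when the separation in space-time tends to infinity. So the contribution of $f_1$ tends to zero as $k\to\infty$. By (6.4), for large $k$,
$$|\langle u(T_k),e^{-i(t-T_k)\Delta}\mathbf 1_n\rangle|\ge\epsilon/2.$$
For the same reason, the $J$ unit vectors $e^{-i(t-T_k)\Delta}\mathbf 1_n$ are asymptotically orthogonal. Bessel's inequality gives $J\epsilon^2/4\le M(u)$. This contradicts (6.3) for small $\epsilon$. ∎

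## Appendix A: proof of Lemma 1.1

We look for standing waves of the truncated equation in the form $s(\varphi_0+g)$, with $0\le s\le2$ and $g=P_cg$ real. Put
$$\mathcal G(s,g)=s^{-1}\tilde f\big(s(\varphi_0+g)\big),\qquad \mathcal G(0,g)=0.$$
The equation $H\phi-\tilde f(\phi)=-\omega\phi$ is then solved by
$$\omega=E_0+\langle\mathcal G,\varphi_0\rangle,\qquad g=(H+E_0)^{-1}P_c\big(\mathcal G-\langle\mathcal G,\varphi_0\rangle g\big).$$
The operator $(H+E_0)^{-1}P_c$ is bounded on $\ell^{2,2}$, see [CT, Appendix A]. By (3.2), $\mathcal G$ and its first derivatives are $O(\varepsilon)$ for $g$ in the unit ball of $\ell^{2,2}$. The contraction principle gives a $C^1$ solution $g(s)$ satisfying (3.3).

Set $\phi[z]=z(\varphi_0+g(|z|))$. For $|z|^2\le1+\delta$ we have
$$\|\phi[z]\|_{\ell^\infty}\le\sqrt{1+\delta}\,\|\varphi_0\|_{\ell^\infty}+C\varepsilon<1-\delta,$$
provided $\delta$ and $\varepsilon$ are small. So $\phi[z]$ is also a standing wave of (1.1). ∎

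## Appendix B: the threshold for energy minimizers

Let $q=0$ and $\sigma>2/d$. We show that some solutions with mass below Weinstein's threshold $\nu$ do not decay. For $\|v\|=1$ put
$$T(v)=\langle-\Delta v,v\rangle\le4d,\qquad \mathcal J(v)=\frac{\sum_n|v(n)|^{2\sigma+2}}{(\sigma+1)T(v)}.$$
Then $\nu^{-\sigma}=\sup\mathcal J$, see [W], and
$$E(\sqrt Mv)=MT(v)\big(1-M^\sigma\mathcal J(v)\big).$$
For $s$ slightly larger than $2/d$, the discrete Gagliardo–Nirenberg inequality [W, §4] gives
$$\sum|v|^{2\sigma+2}\le\sum|v|^{2s+2}\le CT(v)^{sd/2}.$$
So there is $k\in(0,1)$ such that $\mathcal J\le\frac12\nu^{-\sigma}$ whenever $T\le k$.

Choose $M<\nu$ and $v$ with $1-M^\sigma\mathcal J(v)<k/(8d)$. Then $T(v)>k$ and $E(\sqrt Mv)<Mk/2$. On the other hand, every state of mass $M$ on the level $T=k$ has energy at least $Mk/2$.

The solution with data $\sqrt Mv$ therefore satisfies $T(u(t)/\sqrt M)>k$ for all $t$. Hence
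$$\frac1{\sigma+1}\sum_n|u(t,n)|^{2\sigma+2}>\frac{Mk}2\qquad\text{for all }t,$$
and $u$ does not decay. In particular, $M_*<\nu$ for $\sigma\ge\sigma_0$.
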